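\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathcal{T}}

\begin{document}

\title{A Stable Dehn--Lickorish Theorem for Weinstein Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a Weinstein domain of dimension $2n\geq 4$. We prove that every compactly supported symplectomorphism of $F$ of Weinstein type becomes isotopic to a product of Dehn twists along Lagrangian spheres after Weinstein handles are attached to $F$. This class contains all fibered Dehn twists and the monodromies that occur in the Giroux correspondence. The same conclusion holds for commutators of arbitrary compactly supported symplectomorphisms. This answers a question of Lazarev for both classes of maps. We also determine when positive stabilizations suffice, and we prove analogues of the lantern relation and of Powell's theorem in every dimension.
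\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Giroux \cite{G} showed that a closed contact manifold of dimension $2n+1$ is supported by an open book with Weinstein pages, and so is encoded by a symplectomorphism in dimension $2n$. For $n=1$ this description owes much of its usefulness to the theorem of Dehn and Lickorish that every mapping class of a surface is a product of Dehn twists. Relations among the twists then give structural results. For example, the lantern relation implies Powell's theorem that mapping class groups are perfect in genus at least three; see \cite{FM}.
\smallskip

For $n\geq 2$, twists along Lagrangian spheres need not generate. A Weinstein domain can contain no Lagrangian sphere at all and still carry a nontrivial symplectomorphism, such as a fibered Dehn twist of Biran and Giroux \cite{CDK} or one of Seidel's projective twists \cite{S2}. The known factorizations come mostly from algebraic geometry. Acu and Avdek \cite{AA}, in work overlapping with Seidel's, wrote the fibered twist associated with a homogeneous singularity of degree $k$ as a product of $k(k-1)^n$ Dehn twists. Oba \cite{O} and Avdek \cite{Av} compared Lefschetz pencils to find relations between different numbers of twists in dimension four. Lazarev asked whether the Dehn--Lickorish theorem can be recovered by letting the domain grow.

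\begin{question}[Lazarev \cite{L}]
Let $\phi$ be a compactly supported exact symplectomorphism of a Weinstein domain $F$. Is there a Weinstein domain $F'$, containing $F$ as a subdomain, in which $\phi$ is isotopic to a product of right- and left-handed Dehn twists?
\end{question}

The purpose of this paper is to answer this question for the symplectomorphisms to which the Giroux correspondence applies. Write $\Gamma(F)$ for the group of symplectomorphisms of $(F,d\lambda)$ that are the identity near $\partial F$, up to isotopy through such maps. We say that $\phi$ is of \emph{Weinstein type} if $\lambda$ can be joined to $\phi^*\lambda$ by a path of Weinstein primitives of $d\lambda$ that is constant near $\partial F$. This is the condition that makes all pages of the open book $OB(F,\phi)$ Weinstein. It holds for fibered twists and for monodromies of loops of Stein domains with trivialized boundary. A Lagrangian sphere is \emph{nonseparating} if it meets some properly embedded Lagrangian disk transversely in one point. A statement holds \emph{stably} if it holds after Weinstein handles are attached to $F$.
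\smallskip

Throughout, $n\geq 2$ and $F$ is a connected Weinstein domain of dimension $2n$.

\begin{theorem}[Stable generation]\label{main}
Let $\phi\in\Gamma(F)$ be of Weinstein type. There is a Weinstein domain $F'$, obtained from $F$ by attaching handles of index between $2$ and $n$, such that in $\Gamma(F')$
\[
\phi=\tau_{L_1}^{\pm1}\circ\dots\circ\tau_{L_m}^{\pm1}
\]
for some nonseparating Lagrangian spheres $L_1,\dots,L_m\subset F'$.
\end{theorem}

Attaching handles does not change the Floer cohomology of closed exact Lagrangians in $F$, so mapping classes detected in this way remain nontrivial in $F'$. The theorem gives a stable counterpart of the factorization in \cite{AA} with no algebraic hypothesis.

\begin{corollary}[Fibered twists]\label{fibered}
On any Weinstein domain with Boothby--Wang type boundary, the fibered Dehn twist is stably a product of Dehn twists. This includes the projective twists of $T^*\mathbb{RP}^n$, $T^*\mathbb{CP}^m$ and $T^*\mathbb{HP}^m$.
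\end{corollary}

The handles in Theorem \ref{main} may change the contact manifold $OB(F,\phi)$. If we require that they do not, there is exactly one obstruction, and it is topological. A contact manifold is \emph{almost Stein fillable} if its contact structure is homotopic, through almost contact structures, to a Stein fillable one.

\begin{theorem}[Stabilizations]\label{stab}
For $\phi\in\Gamma(F)$ of Weinstein type, the following are equivalent.
\begin{enumerate}
\item Some iterated positive stabilization of $(F,\phi)$ has a product of right- and left-handed Dehn twists as its monodromy.
\item $OB(F,\phi)$ is almost Stein fillable.
\end{enumerate}
When they hold, the spheres in $(1)$ can be taken nonseparating.
\end{theorem}

Lazarev \cite{L} observed that (1) fails for the twist of $T^*\mathbb{RP}^n$, whose open book is $\mathbb{RP}^{2n+1}$. On the other hand, by \cite[Theorem 1.3]{BCS}, condition (2) holds for every $\phi$ if $n=3$ and $F$ is simply connected with torsion-free $H_2$.
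\smallskip

The lantern relation equates four right-handed twists with three, and Oba's relation equates six with four. We determine the possible differences in all dimensions.

\begin{theorem}[Lantern relations]\label{lantern}
Let $d\in\Z$. There is a $2n$-dimensional Weinstein domain with a relation
\[
\tau_{L_1}\circ\dots\circ\tau_{L_p}=\tau_{L'_1}\circ\dots\circ\tau_{L'_q},\qquad p-q=d,
\]
between right-handed twists along nonseparating spheres if and only if $n$ is odd or $d$ is even.
\end{theorem}

Our last theorem concerns arbitrary symplectomorphisms. Let $\det\phi$ be the determinant of the action of $\phi$ on $H_n(F;\mathbb{Q})$.

\begin{theorem}[Commutators]\label{comm}
For every $\phi\in\Gamma(F)$, of Weinstein type or not, the following are equivalent.
\begin{enumerate}
\item $\phi$ is stably a product of commutators.
\item $\phi$ is stably a product of twists along nonseparating spheres, and $\det\phi=1$.
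\end{enumerate}
In particular, if $n$ is odd then every class of Weinstein type is stably a product of commutators. If $n$ is even, this holds exactly for those of determinant $1$.
\end{theorem}

We do not settle Lazarev's question for all symplectomorphisms. Whether every $\phi$ is of Weinstein type is left open in \cite[\S1.1]{BHH}; it is a form of the problem of comparing Liouville and Weinstein homotopies. Theorem \ref{comm} shows that the stable quotient by Dehn twists is in any case abelian.
\smallskip

The deepest input to our proofs is the stabilization theorem of Breen, Honda and Huang \cite{BHH}, which we cite in its arXiv version. We apply it after a negative stabilization, where the classification of overtwisted contact structures \cite{BEM} becomes available. In dimension three this device was used by Giroux and Goodman \cite{GG} and by Etnyre and Fuller \cite{EF}. Lazarev \cite{L} posed his question in terms of open books, and he used overtwisted structures to compare almost contactomorphic manifolds up to Weinstein cobordism. The removal of the bordism obstruction by surgery follows Bowden, Crowley and Stipsicz \cite{BCS,BCS2}. For commutators we use the displacement trick, as in \cite{BIP}. The displacing map is built on a double branched cover, as in \cite[\S18]{S3}, and is an analogue of the swap maps of Baykur and Van Horn-Morris \cite{BV}.
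\medskip

\noindent\textbf{Plan of the Paper}
\begin{itemize}
\item Section \ref{prelim} fixes definitions and treats handle attachments and maps of Weinstein type.
\item Section \ref{books} states the results on open books and Lefschetz fibrations that we use.
\item Section \ref{proofs} introduces a count of Dehn twists, shows that it depends only on the almost contact manifold, and proves Theorems \ref{main} and \ref{stab} and Corollary \ref{fibered}.
\item Section \ref{relations} turns closed almost complex manifolds into relations and proves Theorems \ref{lantern} and \ref{comm}.
\end{itemize}

\section{Preliminaries}\label{prelim}

Our reference for Weinstein structures is \cite{CE}.

\begin{definition}
A Liouville domain $(F,\lambda)$ with Liouville field $Z$ is \emph{Weinstein} if
\begin{equation}\label{grad}
dg(Z)\geq\delta\,(|Z|^2+|dg|^2)
\end{equation}
for some $\delta>0$ and some function $g$ that has $\partial F$ as its regular maximal level set and has only Morse or birth-death critical points.
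\end{definition}

Conjugation by the Liouville flow identifies $\Gamma(F)$ with the compactly supported symplectic mapping class group of the completion $\widehat F$. Since $n\geq2$, we have $H^1(F,\partial F)=0$, so all these symplectomorphisms are exact.

A \emph{Liouville isomorphism} is a diffeomorphism of completions that preserves the Liouville forms up to the differential of a compactly supported function. It induces an isomorphism of the groups $\Gamma$ and a contactomorphism of the boundaries. By Moser's argument, a homotopy of Liouville domains gives a Liouville isomorphism.

\begin{definition}
An \emph{extension} of $F$ is a connected domain $F'$ obtained from $F$ by attaching finitely many Weinstein handles. Extending by the identity gives a homomorphism $\Gamma(F)\to\Gamma(F')$, and we denote a class and its image by the same letter.
\end{definition}

We consider extensions up to Liouville isomorphisms compatible with this homomorphism. Thus an attaching sphere may be moved through isotropic spheres, and a Liouville isomorphism carries extensions of one domain to extensions of the other. A Weinstein domain is an extension of each component of each regular sublevel set. The boundary connected sum $F_1\natural F_2$ is an extension of both summands.

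Lagrangian spheres are always parametrized, and $\tau_L$ denotes the right-handed Dehn twist along $L$. A \emph{Lagrangian disk} in $F$ is properly embedded and tangent to $Z$ near its boundary, which is therefore Legendrian.

\begin{definition}
An $n$-handle is \emph{stabilizing} if it is attached along the boundary of a Lagrangian disk. The union of this disk and the core is the \emph{sphere of the handle}. An extension is \emph{stabilizing} if it is obtained by successive attachments of stabilizing handles.
\end{definition}

The sphere of a stabilizing handle is nonseparating, since it meets the cocore once. Let $\T(F)\subset\Gamma(F)$ be the subgroup generated by twists along nonseparating spheres. It is normal, because $\psi\tau_L\psi^{-1}=\tau_{\psi(L)}$. The \emph{degree} of a word in Dehn twists is the sum of its exponents.

The second part of the next lemma is a form of Lazarev's stacking construction \cite{L}.

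\begin{lemma}\label{position}
\begin{enumerate}
\item A nonseparating sphere in $F$ is nonseparating in every extension of $F$.
\item Two extensions $F_1,F_2$ of $F$ have a common extension $F_3$ such that the two resulting maps $\Gamma(F)\to\Gamma(F_3)$ agree. If $F_1$ and $F_2$ are stabilizing, then $F_3$ can be chosen to be a stabilizing extension of both.
\end{enumerate}
\end{lemma}

\begin{proof}
Isotropic submanifolds of $\partial F$ have dimension at most $n-1$, while $\dim\partial F=2n-1$. Any two can therefore be separated by a small contact isotopy, which extends to a Hamiltonian isotopy supported near $\partial F$. In particular, the boundary of a Lagrangian disk can be moved off the attaching region of a handle $h$. The Liouville flow then continues it to a Lagrangian disk in $F\cup h$. This proves (1).

In the same way, two handles $h,h'$ on $F$ can be made disjoint. Then $F\cup h\cup h'$ is obtained from each of $F\cup h$ and $F\cup h'$ by attaching one handle. A stabilizing handle remains stabilizing, because its disk continues. If $F_1$ and $F_2$ have $a$ and $b$ handles, apply this step $ab$ times to fill an $a\times b$ grid.
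\end{proof}

Conjugation by the Liouville flow also shows that the notion of Weinstein type is unchanged when $F$ is enlarged inside $\widehat F$.

\begin{lemma}\label{type}
\begin{enumerate}
\item The classes of Weinstein type form a subgroup of $\Gamma(F)$, and they are of Weinstein type in every extension.
\item If $\phi$ preserves a function $g$ as in \eqref{grad}, then $\phi$ is of Weinstein type. This applies to fibered Dehn twists. It also applies to the Dehn twist of the disk cotangent bundle $D^*S^n$, for a suitable Weinstein perturbation of the canonical form.
\item Let $F_t$, $t\in S^1$, be a smooth family of Weinstein domains, together with a trivialization of the family of contact manifolds $\partial F_t$. Then its monodromy is of Weinstein type.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Paths of Weinstein primitives can be pulled back by symplectomorphisms, reversed and concatenated, and an isotopy $\phi_s$ gives the path $\phi_s^*\lambda$. In an extension, keep the form fixed on the new handles and patch the functions in a collar of $\partial F$, where $Z$ has no zeros.

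(2) The Liouville fields of $\lambda$ and $\phi^*\lambda$ both satisfy \eqref{grad} for the same $g$, and this inequality is convex in $Z$. So the linear path from $\lambda$ to $\phi^*\lambda$ is Weinstein. A fibered twist is supported in a collar and preserves the collar coordinate, and we may take $g$ to be a function of that coordinate there. For $D^*S^n$, choose a model twist that preserves $|p|$ and is induced by the antipodal map on a neighborhood of the zero section. Perturb the canonical form and the function $|p|^2$ inside that neighborhood, using an even Morse function on $S^n$.

(3) The trivialization identifies the ends of all the completions with the end of one symplectization. Cut them along a fixed distant contact hypersurface; the resulting domains are still Weinstein. Over $[0,1]$ the family is now a path of Weinstein forms $\lambda_t$ on one manifold, constant near the boundary, with $\lambda_1=f^*\lambda_0$ for a diffeomorphism $f$ equal to the identity near the boundary. Moser's argument gives an isotopy $u_t$, also the identity near the boundary, with $u_t^*d\lambda_t=d\lambda_0$. The monodromy is $f\circ u_1$, and $u_t^*\lambda_t$ is the required path.
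\end{proof}

\section{Open Books and Lefschetz Fibrations}\label{books}

\subsection{Contact Open Books}
Let $\lambda_t$ be a path of primitives of $d\lambda$ from $\lambda$ to $\phi^*\lambda$, constant near $\partial F$ and near the ends of $[0,1]$. For large $K$, the form $\lambda_t+K\,dt$ is a contact form on the mapping torus of $\phi$. It extends over $\partial F\times\D^2$ in the usual way. The resulting contact manifold $OB(F,\phi)$ depends only on the class of $\phi$, and its pages are the domains $(F,\lambda_t)$ with a collar added.

Following \cite{BHH}, a supporting open book is \emph{strongly Weinstein} if all its pages are Weinstein, with birth-death points allowed. Thus a class of Weinstein type defines a strongly Weinstein open book.

Let $h$ be a stabilizing handle with sphere $L$. The pairs $(F\cup h,\phi\tau_L)$ and $(F\cup h,\tau_L\phi)$ are \emph{positive stabilizations} of $(F,\phi)$, and $(F\cup h,\phi\tau_L^{-1})$ is a \emph{negative stabilization}. We use the following standard facts; see \cite{G,vK}.
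\begin{itemize}
\item[(O1)] Positive stabilization does not change the contact manifold.
\item[(O2)] $OB(F_1\natural F_2,\phi_1\phi_2)=OB(F_1,\phi_1)\,\#\,OB(F_2,\phi_2)$. The domain $F\natural D^*S^n$ is the result of attaching a stabilizing handle along a small trivial disk, and its sphere is the zero section.
\item[(O3)] $OB(F,\mathrm{id})=\partial(F\times\D^2)$. For any Lagrangian sphere $L$, there is a Weinstein cobordism from $OB(F,\phi)$ to $OB(F,\phi\tau_L)$ with a single handle, of index $n+1$.
\item[(O4)] $OB(F,\phi)$ is the union of two thickened pages. Turning one of them upside down, it is obtained from the other by attaching handles of index at least $n+1$.
\end{itemize}

\subsection{Stein Lefschetz Fibrations}\label{SLF}
A \emph{Stein Lefschetz fibration} \cite[Definition 1.4]{GP} is a holomorphic Lefschetz fibration $\pi:V\to\D^2$ on a compact complex manifold with corners, with distinct critical values, such that the union $\partial_hV$ of the boundaries of the fibers is the regular zero set of a strictly plurisubharmonic function $\rho\leq0$. The critical points of the restrictions of $\rho$ to the fibers form a compact subset of $V\setminus\partial_hV$.

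Let $\kappa:\mathbb{R}_{<0}\to\mathbb{R}$ satisfy $\kappa',\kappa''>0$ and tend to infinity at $0$. Then
\[
\Psi=\kappa(|\pi|^2-1)+\kappa(\rho)
\]
is exhausting and strictly plurisubharmonic on the interior $V^\circ$, and its critical set is compact. The \emph{total space} of $\pi$ is the Stein domain $\{\Psi\leq c\}$, for any $c$ above all critical values of $\Psi$.

\begin{theorem}[{\cite[Theorem 1.5]{GP}, \cite[Theorem 1.1]{CE}}]\label{GPthm}
Every Stein or Weinstein domain is deformation equivalent to the total space of a Stein Lefschetz fibration.
\end{theorem}

\begin{lemma}\label{lef}
Let $X$ be the connected total space of a Stein Lefschetz fibration of complex dimension $n+1$, with regular fiber $P$ and $m$ critical points. Then the monodromy $\mu\in\Gamma(P)$ around $\partial\D^2$ is of Weinstein type and is a product of $m$ right-handed twists along nonseparating spheres. Moreover,
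\[
\partial X=OB(P,\mu)\qquad\text{and}\qquad\chi(X)=\chi(P)-(-1)^nm.
\]
\end{lemma}

\begin{proof}
By Picard--Lefschetz theory, $\mu$ is the product of the twists along the vanishing cycles, $X$ is obtained from $P\times\D^2$ by attaching $m$ handles of index $n+1$, and $\partial X=OB(P,\mu)$; see \cite[\S6]{GP} and \cite[\S16]{S3}. In particular $P$ is connected. The fibers over $\partial\D^2$ form a loop of Stein domains, whose functions have only Morse and birth-death points after a small perturbation. Their contact boundaries are trivialized by the extension over $\D^2$. So $\mu$ is of Weinstein type by Lemma \ref{type}(3).

It remains to see that the vanishing cycles are nonseparating. Near a critical point $x$, choose coordinates with $\pi=\pi(x)+\sum z_j^2$. Add to $\rho$ a small multiple of $\log|z|^2$, cut off away from $x$, and take the regularized maximum of the result with $|z|^2-C$ on a small ball, for $C$ large. This makes $\rho=|z|^2-C$ near $x$ and keeps it strictly plurisubharmonic. The fibers change by a Liouville homotopy that respects the vanishing cycles. In a fiber close to $x$, a set $\{|z|\leq\delta\}$ is now a component of a sublevel set of $\rho$, and it is a disk cotangent bundle of the vanishing cycle. A cotangent fiber meets the vanishing cycle once, and Lemma \ref{position}(1) finishes the proof.
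\end{proof}

\subsection{Setup}
We need three more results from the literature. The first is the uniqueness half of the Giroux correspondence.

\begin{theorem}[Breen--Honda--Huang {\cite[\S1.1]{BHH}}]\label{BHHthm}
Two strongly Weinstein open books that support the same closed contact manifold are related by a finite sequence of positive stabilizations, destabilizations, conjugations, and homotopies through open books with Weinstein pages.
\end{theorem}

The stabilizations in \cite{BHH} are along regular disks, and the homotopies may have swallowtail points. Neither detail matters here. We use only that a conjugation or a homotopy gives a Liouville isomorphism of the pages that matches the classes of the monodromies.

Two contact manifolds are \emph{almost contactomorphic} if some diffeomorphism makes their cooriented almost contact structures homotopic.

\begin{theorem}[{\cite[Theorem 1.1]{CMP}, \cite{BEM}}]\label{OTthm}
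In dimension at least five, a negatively stabilized open book supports an overtwisted contact structure. Two closed connected overtwisted contact manifolds that are almost contactomorphic are contactomorphic.
\end{theorem}

Let $Y^{2n+1}$ be a closed connected almost contact manifold. The classifying map of its stable complex normal bundle has a Moore--Postnikov factorization $Y\to B_Y\to BU$. Here the first map is $n$-connected, and the second is a fibration whose fiber has $\pi_i=0$ for $i\geq n$. This gives a class $[Y]$ in the bordism group $\Omega_{2n+1}(B_Y)$ of stably complex manifolds with a lift to $B_Y$.

\begin{theorem}[Bowden--Crowley--Stipsicz {\cite[Theorem 1.2]{BCS}}]\label{BCSthm}
For $n\geq2$, the manifold $Y$ is almost Stein fillable if and only if $[Y]=0$ in $\Omega_{2n+1}(B_Y)$.
\end{theorem}

\section{Proofs of Theorems \ref{main} and \ref{stab}}\label{proofs}

We compare two open books: the given one, and one that bounds a Lefschetz fibration. Their contact structures agree only up to homotopy, so we first isolate an invariant that sees no more than this.

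\subsection{Counting Twists}

\begin{definition}
For $\phi\in\Gamma(F)$, let $\Delta(F,\phi)\subset\Z$ be the set of degrees of all words in twists along nonseparating spheres that represent $\phi$ in some stabilizing extension of $F$. Put
\[
E(F,\phi)=\{\chi(F)-(-1)^nd \mid d\in\Delta(F,\phi)\}.
\]
\end{definition}

Thus $E(F,\phi)$ is nonempty exactly when $\phi\in\T(F')$ for some stabilizing extension $F'$. The set $E(F,\phi)$ is invariant under Liouville isomorphisms, since these preserve all the notions in its definition.

\begin{lemma}\label{moves}
Let $h$ be a stabilizing handle with sphere $L$, and let $F_1=F\cup h$. Then
\[
E(F_1,\phi\tau_L)=E(F_1,\tau_L\phi)=E(F,\phi),\qquad E(F_1,\phi\tau_L^{-1})=E(F,\phi)+2(-1)^n.
\]
\end{lemma}

\begin{proof}
A stabilizing extension of $F_1$ is one of $F$, so $\Delta(F_1,\phi)\subset\Delta(F,\phi)$. Conversely, suppose that a word represents $\phi$ in a stabilizing extension $F_2$ of $F$. By Lemma \ref{position}, the same word represents $\phi$ in a common stabilizing extension of $F_1$ and $F_2$, and its spheres are still nonseparating. Hence $\Delta(F_1,\phi)=\Delta(F,\phi)$.

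The sphere $L$ is nonseparating in every extension of $F_1$. So multiplying $\phi$ on either side by $\tau_L^{\pm1}$ shifts $\Delta(F_1,\phi)$ by $\pm1$. The formulas follow from $\chi(F_1)=\chi(F)+(-1)^n$.
\end{proof}

\subsection{Comparison of Two Open Books}

\begin{proposition}\label{key}
Let $\phi_i\in\Gamma(F_i)$, $i=1,2$, be of Weinstein type. If $OB(F_1,\phi_1)$ and $OB(F_2,\phi_2)$ are almost contactomorphic, then $E(F_1,\phi_1)=E(F_2,\phi_2)$.
\end{proposition}

\begin{proof}
Let $\tau$ be the twist of $D^*S^n$, let $S=OB(D^*S^n,\tau^{-1})$, and let $Y_i=OB(F_i,\phi_i)$. Consider the negative stabilizations
\[
(F_i^-,\phi_i^-)=(F_i\natural D^*S^n,\ \phi_i\tau^{-1}).
\]
By parts (1) and (2) of Lemma \ref{type}, the class $\phi_i^-$ is of Weinstein type, so its open book is strongly Weinstein. By (O2) it supports $Y_i\#S$.

The manifolds $Y_1\#S$ and $Y_2\#S$ are almost contactomorphic, because $Y_1$ and $Y_2$ are. By Theorem \ref{OTthm} they are both overtwisted, and hence contactomorphic. Theorem \ref{BHHthm} now connects the two open books by positive stabilizations, destabilizations and Liouville isomorphisms. By Lemma \ref{moves}, none of these changes $E$. Therefore
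\[
E(F_1,\phi_1)+2(-1)^n=E(F_1^-,\phi_1^-)=E(F_2^-,\phi_2^-)=E(F_2,\phi_2)+2(-1)^n.\qedhere
\]
\end{proof}

\begin{corollary}\label{filling}
Let $\phi\in\Gamma(F)$ be of Weinstein type. If $OB(F,\phi)$ is almost contactomorphic to the boundary of a Stein domain $X$, then $\chi(X)\in E(F,\phi)$.
\end{corollary}

\begin{proof}
By Theorem \ref{GPthm} and Lemma \ref{lef}, we have $\partial X=OB(P,\mu)$ with $\mu$ of Weinstein type and $\chi(X)\in E(P,\mu)$. Apply Proposition \ref{key}.
\end{proof}

\subsection{Proof of Theorem \ref{stab}}
Let $Y=OB(F,\phi)$, and suppose first that $Y$ is almost Stein fillable. By Corollary \ref{filling}, we have $\phi\in\T(F')$ for some stabilizing extension $F'$. Let $L_1,\dots,L_r$ be the spheres of its handles. Then $(F',\phi\tau_{L_1}\cdots\tau_{L_r})$ is an iterated positive stabilization of $(F,\phi)$, and its monodromy lies in $\T(F')$.

Conversely, suppose that (1) holds. By (O1), we have $Y=OB(F',\psi)$ with $\psi$ a product of twists. Start with $F'\times\D^2$ and attach one cobordism from (O3) for each letter of $\psi$, turning it upside down when the letter is left-handed. Reversing a cobordism preserves its stable complex structure, up to the usual change of orientation. We obtain a stably complex manifold $X^{2n+2}$ with boundary $Y$.

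Seen from $Y$, each of these cobordisms has one handle of index $n+1$, and $F'\times\D^2$ has only handles of index at least $n+2$. The fiber of $B_Y\to BU$ has $\pi_i=0$ for $i\geq n$, so the lift $Y\to B_Y$ extends over all these handles. Thus $[Y]=0$, and Theorem \ref{BCSthm} gives (2). \qed

\subsection{Proof of Theorem \ref{main}}
We attach handles to remove the obstruction of Theorem \ref{stab}.

\begin{claim}
$F$ has an extension $F_1$, using handles of index between $2$ and $n$, such that the map $F_1\to BU$ classifying the stable complex tangent bundle is $n$-connected.
\end{claim}

\begin{proof}
We first show that, for $2\leq k\leq n$, any element of $\pi_k(BU,F)$ can be killed by a Weinstein $k$-handle. Such an element is a map $f:S^{k-1}\to F$ with a stable complex trivialization of $f^*TF$. The pair $(F,\partial F)$ is $(n-1)$-connected, so we may assume that $f$ maps to $\partial F$, where $TF=\xi\oplus\C$. The tangent bundle of the standard $k$-handle is trivial, and along the attaching sphere it splits as
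\[
\big((TS^{k-1}\otimes\C)\oplus\C^{n-k}\big)\oplus\C.
\]
The trivialization of $f^*TF$ therefore gives a stable isomorphism
\[
(TS^{k-1}\otimes\C)\oplus\C^{n-k}\longrightarrow f^*\xi.
\]
It is homotopic to an actual isomorphism, because $U/U(n-1)$ is $(2n-2)$-connected. By Gromov's $h$-principle \cite[Chapter 7]{CE}, this isomorphism comes, up to homotopy, from an isotropic immersion with trivialized conformal symplectic normal bundle. Since $2(k-1)<2n-1$, a generic such immersion is an embedding. The Weinstein handle attached along it kills the given element.

As $BU$ is simply connected, $\pi_2(BU,F)$ maps onto $\pi_1(F)$. Finitely many $2$-handles therefore make the domain simply connected. After that, the first nonzero group $\pi_k(BU,F)$ is isomorphic to $H_k(BU,F)$, which is finitely generated. We kill these groups for $k=2,\dots,n$ in turn.
\end{proof}

The class $\phi$ is of Weinstein type in $F_1$ by Lemma \ref{type}(1). Let $Y_1=OB(F_1,\phi)$. By (O4), the inclusion of a page in $Y_1$ is $n$-connected. The stable complex tangent bundle of $Y_1$ restricts to that of the page, so its classifying map $Y_1\to BU$ is $n$-connected. The same holds for the normal bundle, since inversion is a homotopy equivalence of $BU$. Hence $B_{Y_1}=BU$.

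The complex bordism group $\Omega^U_{2n+1}$ vanishes \cite{St}, so $Y_1$ is almost Stein fillable by Theorem \ref{BCSthm}. Corollary \ref{filling} gives a stabilizing extension $F'$ of $F_1$ with $\phi\in\T(F')$. \qed
\smallskip

Corollary \ref{fibered} follows from Theorem \ref{main} and Lemma \ref{type}(2). The projective twists are fibered twists, because the geodesic flows of the standard metrics define free circle actions on the unit cotangent bundles.

\begin{remark}
If $c_1(F)=0$ and $n$ is not divisible by $4$, then $F'$ can be chosen with $c_1(F')=0$. Indeed, the same argument with $BSU$ in place of $BU$ gives $B_{Y_1}=BSU$. The group $\Omega^{SU}_{2n+1}$ vanishes unless $2n+1\equiv1\pmod 8$ \cite{St}. Finally, $F'$ is a page of an open book on $Y_1$, and $c_1(Y_1)=0$.
\end{remark}

\section{Relations and Commutators}\label{relations}

We first record two facts about determinants. By the Picard--Lefschetz formula, a Dehn twist acts on $H_n$ as a transvection when $n$ is odd and as a reflection when $n$ is even. Hence
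\begin{equation}\label{det}
\det\tau_L=(-1)^{n+1}.
\end{equation}
Also, $\det\phi$ does not change under an extension $F\subset F'$. The reason is that the sequence $0\to H_n(F)\to H_n(F')\to H_n(F',F)$ is exact, and $\phi$ acts trivially on the last group by excision.

\subsection{From Almost Complex Manifolds to Mapping Class Group Relations}
We prove Theorem \ref{lantern}. When $n$ is even, \eqref{det} forces $p-q$ to be even. For the converse we need the following.

\begin{claim}
Let $(N,J)$ be a closed connected almost complex manifold of dimension $2n+2$. There are connected Stein domains $X_1,X_2$ of dimension $2n+2$ with almost contactomorphic boundaries such that $\chi(X_1)=\chi(N)$ and $\chi(X_2)=0$.
\end{claim}

\begin{proof}
Take a handle decomposition of $N$, ordered by index, with one handle of index $0$ and one of top index. Let $c$ be the sum of $(-1)^{\mathrm{index}}$ over the handles of index greater than $n+1$, and let $a=|c|$. Create $a$ cancelling pairs of indices $(n,n+1)$ and $a$ cancelling pairs of indices $(n+1,n+2)$.

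Let $X_2$ be the union of all handles of index greater than $n+1$ and of $j$ handles of index $n+1$, where $j=a+(-1)^nc$. This is possible since $0\leq j\leq 2a$. Let $X_1$ be the union of the remaining handles, and let $Y$ be the common boundary. After $X_2$ is turned upside down, both pieces have only handles of index at most $n+1$, and
\[
\chi(X_2)=c+(-1)^n(a-j)=0,\qquad\chi(X_1)=\chi(N).
\]

Since $\chi(X_2)=0$, there is a nowhere vanishing vector field $v$ on $X_2$ that points outward along $Y$. Split $TX_2=\C v\oplus\eta$ as a complex bundle, with $\eta=TY\cap JTY$ along $Y$. Define $J_2$ to be $J$ on $\eta$ and $-J$ on $\C v$. The outward normal of $X_1$ is $-v$, that of $X_2$ is $v$, and $J(-v)=J_2v$. So $(X_1,J)$ and $(X_2,J_2)$ induce the same cooriented almost contact structure on $Y$. Because $2n+2>4$, Eliashberg's existence theorem \cite{CE} deforms both almost complex structures to Stein structures.
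\end{proof}

Let $A\subset\Z$ be the set of degrees of words in twists along nonseparating spheres that are trivial in $\Gamma(R)$ for some connected $2n$-dimensional Weinstein domain $R$. Taking inverses and boundary connected sums shows that $A$ is a subgroup.

Given $N$ as in the claim, write $\partial X_1=OB(P,\mu)$ as in Lemma \ref{lef}. By Corollary \ref{filling}, both $\chi(N)$ and $0$ belong to $E(P,\mu)$. Thus $\mu$ is represented, in two stabilizing extensions of $P$, by words whose degrees differ by $\chi(N)$. These words are equal in a common extension, so $\chi(N)\in A$.

Taking $N=\mathbb{CP}^{n+1}$ and $N=\mathbb{CP}^1\times\mathbb{CP}^n$ shows that $A$ contains $n+2$ and $2n+2$. Therefore $A=\Z$ for $n$ odd and $A=2\Z$ for $n$ even. Finally, in a trivial word of degree $d$, the identity
\[
\tau_L^{-1}\tau_{L'}=\tau_{\tau_L^{-1}(L')}\,\tau_L^{-1}
\]
moves all left-handed twists to the right end and keeps all spheres nonseparating. Moving those twists to the other side of the equation gives a relation between right-handed twists with $p-q=d$. \qed

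\subsection{Exchanging Two Copies of a Domain}
This subsection does not use Theorem \ref{BHHthm}.

\begin{proposition}\label{swap}
There are an extension $F'$ of $F$ and a product $\sigma\in\Gamma(F')$ of $m$ right-handed twists along nonseparating spheres with the following property. If $H$ is the image of $\Gamma(F)$ in $\Gamma(F')$, then every element of $\sigma H\sigma^{-1}$ commutes with every element of $H$. Consequently, every commutator in $\Gamma(F)$ is a product of $4m$ twists along nonseparating spheres in $F'$.
\end{proposition}

\begin{proof}
By Theorem \ref{GPthm}, we may assume that $F=\{\Psi\leq c_0\}$ is the total space of a Stein Lefschetz fibration $\pi:V\to\D^2$, in the notation of Section \ref{SLF}. Let $m$ be the number of its critical points. Choose $r<1$ such that $|\pi|<r$ on $F$ and at these points. Define
\[
p:V^\circ\times\C\to\C,\qquad p(x,z)=\pi(x)-z^2,\qquad\Sigma_t=p^{-1}(t).
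\]
The map $p$ has $m$ nondegenerate critical points, with distinct values in $\{|t|<r\}$. The fiber $\Sigma_t$ is the double cover of $V^\circ$ branched along $\pi^{-1}(t)$.

Let $(x,z)$ be a critical point of the function $\Psi(x)$ on $\Sigma_t$, or a singular point of $\Sigma_t$. If $z\neq0$, then $x$ is critical for $\Psi$. If $z=0$, then $x$ is critical for $\pi$ or for the restriction of $\rho$ to $\pi^{-1}(t)$. For $|t|\leq r$, all such $x$ lie in a compact subset of $V^\circ$. Choose $c_1>c_0$ with $\Psi<c_1$ on that subset.

For small $\epsilon>0$, the strictly plurisubharmonic function $\Psi_\epsilon=\Psi(x)+\epsilon|z|^2$ then has $c_1$ as a regular value on every $\Sigma_t$ with $|t|\leq r$. So $p$ restricts to a Stein Lefschetz fibration over $\{|t|\leq r\}$, of complex dimension $n+1$, with fibers
\[
F'_t=\Sigma_t\cap\{\Psi_\epsilon\leq c_1\}.
\]
These fibers are connected, since their branch loci are nonempty. By Lemma \ref{lef}, the monodromy $\sigma\in\Gamma(F'_r)$ is a product of $m$ right-handed twists along nonseparating spheres.

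Now let $|t|=r$. Since $|\pi|<r$ on $F$, the part of $\Sigma_t$ over $F$ consists of the two sheets
\[
z=\pm\sqrt{-t}\,\sqrt{1-\pi(x)/t}.
\]
They are exchanged when $t$ goes once around the circle. For small $\epsilon$, the sublevel set $\Sigma_t\cap\{\Psi_\epsilon\leq c_0\}$ is therefore the disjoint union of two Stein domains $F_t^+$ and $F_t^-$, which are exchanged as well. Letting $\epsilon$ tend to $0$ deforms each of them to $F$. Hence $F'=F'_r$ is an extension of $F_r^+\cong F$.

Let $H^\pm\subset\Gamma(F')$ be the images of $\Gamma(F_r^\pm)$, so that $H=H^+$. These subgroups commute, because their elements have disjoint supports. By Moser's argument and the Liouville flow, a class in $\Gamma(F_r^+)$ continues along the circle to a continuous family of compactly supported symplectomorphisms of the domains $F_t^+$. Extend this family by the identity to the domains $F'_t$. After one turn we reach a class in $H^-$. On the other hand, transport around the circle acts on $\Gamma(F')$ as conjugation by $\sigma$. Thus $\sigma H^+\sigma^{-1}\subset H^-$.

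For $\phi,\psi\in H$, the element $\sigma\phi^{-1}\sigma^{-1}$ commutes with both $\phi$ and $\psi$. With $[a,b]=aba^{-1}b^{-1}$, this gives
\[
[\phi,\psi]=[[\phi,\sigma],\psi].
\]
The right side is a product of four conjugates of $\sigma^{\pm1}$.
\end{proof}

\subsection{Proof of Theorem \ref{comm}}
We need one more analogue of a fact about surfaces.

\begin{lemma}\label{conj}
If $L_1,L_2\subset F$ are nonseparating spheres, then $\tau_{L_1}$ and $\tau_{L_2}$ are conjugate in some extension of $F$.
\end{lemma}

\begin{proof}
If two Lagrangian spheres meet transversely in one point, their twists satisfy the braid relation and so are conjugate \cite[Appendix]{S1}, \cite[\S16]{S3}. This holds for any parametrizations. Indeed, after an isotopy and possibly a reflection of one of them, the two parametrizations extend to a symplectic embedding of a small standard plumbing. It therefore suffices to join $L_1$ to $L_2$ by a chain of spheres in which consecutive members meet once.

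Choose Lagrangian disks $D_i$ meeting $L_i$ once, with disjoint boundaries. Attach stabilizing handles along both, and let $S_i$ be their spheres and $C_i$ their cocores. The disks $C_1$ and $C_2$ are disjoint, and $C_i$ meets $S_i$ once and misses the other sphere.

Attach a $1$-handle with one foot on $\partial C_1$ and the other on $\partial C_2$. It contains a Lagrangian band that joins $C_1$ and $C_2$ into a single Lagrangian disk. Attach a stabilizing handle along this disk, and let $S$ be its sphere. The required chain is $L_1,S_1,S,S_2,L_2$.
\end{proof}

Suppose that $\phi$ is a product of commutators in an extension $F_1$. Then $\det\phi=1$, and Proposition \ref{swap}, applied to $F_1$, shows that $\phi$ is stably a product of twists along nonseparating spheres. Thus (1) implies (2).

Conversely, suppose that $\det\phi=1$ and that $\phi$ is represented in an extension $F_1$ by a word of degree $d$ in twists along nonseparating spheres. If $n$ is even, then $d$ is even by \eqref{det}. In either case, Theorem \ref{lantern} provides a Weinstein domain $R$ with a trivial word of degree $-d$. So in $F_1\natural R$ the class $\phi$ is represented by a word of degree zero. By repeated use of Lemma \ref{conj}, all the twists in this word become conjugate in a further extension. The word then vanishes in the abelianization, which proves (1).

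The last assertions of the theorem follow from Theorem \ref{main} and \eqref{det}. \qed

\begin{remark}
The stable statements can be collected in one group. A domain has only countably many extensions up to isotopy of the attaching data. By Lemma \ref{position} and a diagonal argument, there is a sequence of extensions $F\subset F_1\subset F_2\subset\cdots$ such that every extension of any $F_i$ has some $F_j$ as an extension. Put $\Gamma_\infty=\varinjlim\Gamma(F_i)$ and $\T_\infty=\varinjlim\T(F_i)$. Then $\T_\infty$ contains every class of Weinstein type. It equals $[\Gamma_\infty,\Gamma_\infty]$ when $n$ is odd, and contains $[\Gamma_\infty,\Gamma_\infty]$ with index two when $n$ is even. The remaining case of Lazarev's question would follow from the vanishing of the abelian group $\Gamma_\infty/\T_\infty$.
\end{remark}

\end{document}
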